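# The invariant subset problem on Banach spaces with a symmetric basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite matrix, with bounded row and column sums, that acts on every Banach space with a symmetric basis so that every non-zero vector has a dense orbit. Consequently, every separable Banach space containing a complemented subspace with a symmetric basis carries an operator with no non-trivial closed invariant subset. This includes Hilbert space and all the spaces $\ell_p$ and $L_p[0,1]$, $1\le p<\infty$, over the real or complex scalars.

## 1. Introduction

An operator $T$ on a Banach space $X$ is *hypertransitive* if the orbit $\{T^nx:n\ge0\}$ is dense for every $x\ne0$. Equivalently, its only non-empty closed invariant sets are $\{0\}$ and $X$. The *invariant subset problem* asks whether every operator on $X$ has some other closed invariant set. A hypertransitive operator is in particular a counterexample to the invariant subspace problem.

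Hájek and Smith [HS] studied how far the behaviour of all the orbits of one operator can be prescribed. They worked on spaces containing a complemented subspace with a symmetric basis, and constructed operators for which the set of vectors whose orbits tend to infinity is non-empty and nowhere dense. Augé [Au] then showed that this set can be non-empty and non-dense in any separable infinite-dimensional space. We solve the invariant subset problem on every separable space in the class considered by Hájek and Smith.

Throughout, $\mathbb K$ is $\mathbb R$ or $\mathbb C$, and symmetric bases are infinite and normalised.

**Theorem A.** *For every $\varepsilon>0$ there is a matrix $T=(t_{ij})_{i,j\ge1}$ over $\mathbb K$ such that*
$$\sup_i\sum_j|t_{ij}|\le1+\varepsilon,\qquad \sup_j\sum_i|t_{ij}|\le1+\varepsilon,$$
*and $T$ defines a hypertransitive operator on every Banach space $Z$ over $\mathbb K$ with a symmetric basis. If $Z$ is reflexive, then $T^*$ is also hypertransitive.*

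**Theorem B.** *Every separable Banach space containing a complemented subspace with a symmetric basis carries a hypertransitive operator.*

Separability is clearly necessary. Some further hypothesis is also needed, since every operator on the Argyros–Haydon space has a non-trivial closed invariant subspace [AH].

### Previous results

Enflo [En] and Read [R1] constructed operators without non-trivial closed invariant subspaces. Read [R2] constructed a hypertransitive operator on $\ell_1$. Grivaux and Roginskaya [GR2] extended Read's method to a large class of non-reflexive spaces. On Hilbert space they constructed operators all of whose orbit closures are subspaces, and whose non-hypercyclic vectors form a very small set [GR1].

In December 2026, Claude [Cl] gave a counterexample to the invariant *subspace* problem on complex Hilbert space; see Badea's exposition [Ba]. Quasinilpotent counterexamples followed, on real and complex Hilbert spaces [Q1] and on reflexive $L^p$ spaces [Q2]. All orbits of a quasinilpotent operator tend to zero, so those operators have many closed invariant sets. Invariant convex sets of operators without invariant subspaces are studied in [Cv].

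### What is new

We exclude all non-trivial closed invariant sets, and we do so on the whole class above. This includes $\ell_p$ and $L_p$ for $1<p<\infty$, the separable Orlicz and Lorentz sequence spaces, and the Schatten classes. It also includes spaces for which I know of no earlier counterexample even to the invariant subspace problem, such as the uniformly convex Figiel–Johnson space with a symmetric basis that contains no $\ell_p$ [FJ]. Moreover, a single matrix works for all symmetric bases at once.

I know the preprints [Cl, Ba, Q1, Q2, Cv] only through excerpts and citations. No result from them is used, but the techniques may overlap. The paper [Cv] alludes to the construction of a Hilbert space operator with no non-trivial closed invariant subset. I have not seen such a construction, and I claim no priority for the case $Z=\ell_2$ taken alone.

Two ideas below come from Read's constructions and from [GR1]. One is to approximate polynomials in $T$ by powers of $T$. The other is to achieve this with long shifts whose weights are close to $1$.

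### The idea of the proof

We repeatedly replace a nilpotent matrix $S$ by a small perturbation $S'$ of $S\oplus S\oplus U$, where $U$ is a contraction. The new matrix has two properties.

- Polynomials in $S'$ can act almost independently on the two copies of $S$.
- $S'$ is a single Jordan block in which the second copy lies above the first. So a vector with a non-zero component in the second copy can be sent by a polynomial to any vector in the first.

Such a polynomial is very large, and the usual difficulty is to control its effect on the tail of the vector. Here we use the first property to choose the polynomial afresh on each later copy, as a function $\Phi_\xi$ of the vector $\xi$ found there. The effect on the tail is then governed by the Lipschitz constant of the non-linear map $\xi\mapsto\Phi_\xi(S')\xi$. That constant can be small even when the polynomials are large.

## 2. Conventions

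Let $\mathcal P$ be the space of polynomials over $\mathbb K$ with zero constant term. For $q=\sum q_jz^j$ put
$$\|q\|_1=\sum|q_j|,\qquad L(q)=\sum j2^{j-1}|q_j|.$$
For a finite or infinite matrix $B=(b_{ij})$ put
$$\|B\|_s=\max\Big\{\sup_i\sum_j|b_{ij}|,\ \sup_j\sum_i|b_{ij}|\Big\},\qquad \|B\|_\Sigma=\sum_{i,j}|b_{ij}|.$$
Both norms are submultiplicative. We have $\|B\|_s\le\|B\|_\Sigma$, $\|\bigoplus B_i\|_s=\sup\|B_i\|_s$, and $\|B\xi\|_1\le\|B\|_\Sigma\|\xi\|_\infty$. Also,
$$\|q(A)-q(B)\|_s\le L(q)\|A-B\|_s\quad\text{if }\|A\|_s,\|B\|_s\le2. \tag{1}$$
We write $e_j$ for the coordinate vectors and $|\xi|$ for the vector of moduli of $\xi$. Inequalities between vectors are coordinatewise.

Let $Z$ have a symmetric basis. After renorming, $Z$ is a sequence space whose norm is invariant under permutations and unimodular multipliers, and $\|x\|_\infty\le\|x\|\le\|x\|_1$. In particular $|x'|\le|x|$ implies $\|x'\|\le\|x\|$. Moreover,
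$$\|Bx\|\le\|B\|_s\|x\|\qquad(x\in Z). \tag{2}$$
Indeed, a finite non-negative square matrix with row and column sums at most $1$ is dominated entrywise by a doubly stochastic matrix. By Birkhoff's theorem, the latter is a convex combination of permutation matrices. The infinite case follows by truncation and density.

## 3. Doubling a nilpotent matrix

**Lemma 1 (roots).** *Let $S$ be a nilpotent $d\times d$ matrix.*

*(i) For every $\varepsilon>0$ there are a larger nilpotent matrix $R$ and a number $\tau>0$ such that*
$$\|R-S\oplus0\|_\Sigma<\varepsilon,\qquad \|\tau^{-1}R^{d+1}-S\oplus0\|_\Sigma<\varepsilon.$$

*(ii) Let $p\in\mathcal P$. For $k>d$ there are nilpotent matrices $R_k$ and $J_k$, with $\|J_k\|_s\le1$ and $J_k^k=0$, such that, as $k\to\infty$,*
$$\|R_k-S\oplus J_k\|_s\to0,\qquad \|q(R_k^k)-q(p(S))\oplus0\|_\Sigma\to0\quad\text{for each }q\in\mathcal P.$$

*Proof.* Let $V=\mathbb K^d$, $p\in\mathcal P$ and $k>d$. Let $R$ be multiplication by $t$ on the quotient
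$$V[t]\big/(t^k-p(S))V[t],$$
where $V[t]$ is the space of polynomials with coefficients in $V$. By division, each class has a unique representative of the form
$$v_0+(t-S)\sum_{j=1}^{k-1}t^{j-1}v_j,\qquad v_j\in V.$$
Since $S^k=0$, we have $t^k=(t-S)\sum_{j=1}^kt^{j-1}S^{k-j}$. Hence $R$ sends $(v_0,\dots,v_{k-1})$ to $(v_0',\dots,v_{k-1}')$, where
$$v_0'=Sv_0+p(S)v_{k-1},\qquad v_j'=v_{j-1}-S^{k-j}v_{k-1}\quad(1\le j<k).$$
The operator $R^k$ acts as $p(S)$ on each coordinate, so $R$ is nilpotent.

Fix a Jordan basis $\beta_1,\dots,\beta_d$, with $S\beta_i\in\{0,\beta_{i+1}\}$. For $\theta>0$ define $C\beta_i=\theta^i\beta_i$, so that $CSC^{-1}=\theta S$. For $\lambda,\rho>0$, replace each coordinate $v_j$ with $j\ge1$ by $\lambda\rho^{j-1}Cv_j$. In these coordinates
$$R^k=p(S)\oplus p(\theta S)\oplus\dots\oplus p(\theta S). \tag{3}$$
Let $J_k$ be the forward shift on $V^{k-1}$. The only possibly non-zero $d\times d$ blocks of $R-S\oplus\rho J_k$ are
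$$\lambda C,\qquad \lambda^{-1}\rho^{2-k}p(S)C^{-1},\qquad -\rho^{1-i}(\theta S)^i\quad(1\le i<d), \tag{4}$$
each occurring once.

For (i), take $k=d+1$ and $p(z)=\tau z$. Choose $\rho=\theta$ small, then $\lambda$ small, and then $\tau$ small. Both estimates follow from (3) and (4).

For (ii), take
$$\theta=k^{-2},\qquad \rho=e^{1/\sqrt k},\qquad \lambda=e^{-\sqrt k/2}.$$
The norms of $C$ and $C^{-1}$ grow at most polynomially in $k$, and $\lambda^{-1}\rho^{2-k}=\rho^2e^{-\sqrt k/2}$. So all the blocks in (4) tend to zero. Since $\rho\to1$, the first limit follows. By (3), the second error equals $(k-1)\|q(p(k^{-2}S))\|_\Sigma=O(1/k)$. ∎

Let $S$ be a nilpotent $d\times d$ matrix, and let $p\in\mathcal P$ satisfy $p'(0)\ne0$. An *$\varepsilon$-doubling* of $(S,p)$ is a matrix $S'$ on
$$\mathbb K^{d'}=\mathbb K^d\oplus\mathbb K^d\oplus\mathbb K^{d'-2d},\qquad d'>2d,$$
together with a matrix $U$ on the third summand, polynomials $f,g\in\mathcal P$ and an integer $k\ge1$, satisfying the conditions below. We write vectors of $\mathbb K^{d'}$ as $\xi=(a,b,w)$.

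- **(D1)** $\|U\|_s\le1$, and the first row and first column of $U$ vanish.
- **(D2)** $\|S'-S\oplus S\oplus U\|_s<\varepsilon$ and $\|(S')^k-p(S)\oplus p(S)\oplus U^k\|_s<\varepsilon$.
- **(D3)** $\|f\|_1,\|g\|_1<\varepsilon$, and
$$\|f(S')-S\oplus0\oplus0\|_\Sigma<\varepsilon,\qquad \|g(S')-0\oplus S\oplus0\|_\Sigma<\varepsilon.$$
- **(D4)** $S'$ is similar to a single nilpotent Jordan block. For some $\nu\ge1$, every vector in $\operatorname{ran}(S')^\nu$ has $b=0$, and every vector $(a,0,0)$ lies in $\operatorname{ran}(S')^{2\nu}$.

**Lemma 2.** *An $\varepsilon$-doubling exists for every $\varepsilon>0$.*

*Proof.* We enlarge the two copies of $S$ separately and then join them. There are four steps. In each, "$\approx$" denotes an error that can be made arbitrarily small while the earlier choices stay fixed. Errors are measured in $\|\cdot\|_\Sigma$ unless stated otherwise.

*Step 1.* Put $A_0=S$, and let $B_0$ and $\tau$ be given by Lemma 1(i). Put $g_0(z)=z^{d+1}/\tau$ and $f_0(z)=z-g_0(z)$. Then $B_0\approx S\oplus0$, $p(B_0)\approx p(S)\oplus0$, and
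$$f_0(A_0)=S,\qquad g_0(A_0)=0,\qquad f_0(B_0)\approx0,\qquad g_0(B_0)\approx S\oplus0.$$

*Step 2.* Since $p'(0)\ne0$, a truncation $h\in\mathcal P$ of the formal inverse of $p$ satisfies $h(p(A_0))=A_0$ and $h(p(B_0))=B_0$. Apply Lemma 1(ii) to $A_0$ and to $B_0$, with the polynomial $p$ and the same large $k$. Call the results $A_1$ and $B_1$. Put $f_1(z)=f_0(h(z^k))$ and $g_1(z)=g_0(h(z^k))$. Then
$$f_1(A_1)\approx f_0(A_0)\oplus0,\qquad g_1(A_1)\approx g_0(A_0)\oplus0,\qquad A_1^k\approx p(A_0)\oplus0.$$
Also $A_1\approx A_0\oplus J_k$ in $\|\cdot\|_s$, with $J_k^k=0$. The same statements hold for $B_1$.

*Step 3.* Choose $M$ so large that $f_1(z/M)$ and $g_1(z/M)$ have $\|\cdot\|_1$-norm less than $\varepsilon$. Apply Lemma 1(ii) to $A_1$ and to $B_1$, with the polynomial $Mz$ and the same large exponent $l$. Call the results $A_2$ and $B_2$. Put $f(z)=f_1(z^l/M)$ and $g(z)=g_1(z^l/M)$. Then $\|f\|_1,\|g\|_1<\varepsilon$, and
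$$f(A_2)\approx f_1(A_1)\oplus0,\qquad g(A_2)\approx g_1(A_1)\oplus0.$$
In $\|\cdot\|_s$ we have $A_2\approx A_1\oplus J_l$, and hence $A_2^k\approx A_1^k\oplus J_l^k$. The same statements hold for $B_2$.

*Step 4.* Let $\nu$ be the size of $B_2$, and form $A_2\oplus B_2\oplus0_\nu$. Reorder the coordinates so that the original copies of $\mathbb K^d$ in $A_2$ and $B_2$ come first and second, followed by the block $0_\nu$. Let $U$ be the direct sum of all the zero blocks and shifts that have been added. If the errors above are small enough, then (D1)–(D3) hold.

Choose a basis $\beta_0,\dots,\beta_{d'-1}$ by listing bases of the spaces of $B_2$, $0_\nu$ and $A_2$, in that order, so that our matrix is strictly lower triangular. Add a small non-zero multiple of the shift $\beta_i\mapsto\beta_{i+1}$, where $\beta_{d'}=0$. This preserves (D1)–(D3) and makes every subdiagonal entry non-zero. The resulting matrix $S'$ satisfies
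$$\operatorname{ran}(S')^j=\operatorname{span}\{\beta_i:i\ge j\},$$
which gives (D4). ∎

## 4. Polynomials depending on the vector

For a map $G$ from a subset of a finite-dimensional coordinate space into another such space, put
$$[G]=\max\Big\{\sup_\xi\|G(\xi)\|_1,\ \sup_{\xi\ne\eta}\frac{\|G(\xi)-G(\eta)\|_1}{\|\xi-\eta\|_\infty}\Big\}.$$

**Lemma 3 (Lipschitz division).** *Let $S$ be similar to a nilpotent Jordan block of size $N$. Let $K\subset\mathbb K^N$ be compact and disjoint from $\operatorname{ran}S^\nu$, and let $t\in\operatorname{ran}S^{2\nu}$. For every $\varepsilon>0$ there are Lipschitz functions $c_1,\dots,c_{N-1}:K\to\mathbb K$ such that the map*
$$G(\xi)=\sum_{j=1}^{N-1}c_j(\xi)S^j\xi-t\qquad(\xi\in K)$$
*satisfies $[G]<\varepsilon$.*

*Proof.* Identify vectors with polynomials $\xi(z)=\sum_{l<N}\xi_lz^l$, so that $S$ is multiplication by $z$ modulo $z^N$. Then $z^{2\nu}$ divides $t$, and $\max_{l<\nu}|\xi_l|$ is bounded away from zero on $K$. Let $0<r<1$. All constants below are independent of $r$.

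A non-zero polynomial $P$ of degree less than $N$ has no zero on at least one of the $N$ complex circles $|\zeta|=i/N$, $1\le i\le N$. By compactness and homogeneity, there is $\kappa_N>0$ with
$$\max_i\min_{|\zeta|=i/N}|P(\zeta)|\ge\kappa_N\|P\|_1.$$
Let $\Gamma_i$ be the circle $|\zeta|=ri/N$, and put $m_i(\xi)=\min_{\zeta\in\Gamma_i}|\xi(\zeta)|$. Applying the last inequality to $\xi(rz)$, we find $\kappa>0$ such that
$$\max_i m_i(\xi)\ge2\mu\quad(\xi\in K),\qquad\text{where }\mu=\kappa r^{\nu-1}.$$
The functions $m_i$ have Lipschitz constants $O(1)$. Put
$$h_i=\min\{1,(m_i/\mu-1)_+\},\qquad \pi_i=h_i\Big/\sum_lh_l.$$
The denominator is at least $1$ on $K$. So $(\pi_i)$ is a partition of unity on $K$ with Lipschitz constants $O(1/\mu)$, and $m_i\ge\mu$ wherever $\pi_i\ne0$.

For $\zeta\in\Gamma_i$ put
$$u_i(\xi,\zeta)=\pi_i(\xi)\,\frac{t(\zeta)}{\xi(\zeta)},$$
taken to be $0$ when $\pi_i(\xi)=0$. If $\pi_i(\xi)$ and $\pi_i(\eta)$ are both non-zero, then
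$$\Big|\frac{\pi_i(\xi)}{\xi(\zeta)}-\frac{\pi_i(\eta)}{\eta(\zeta)}\Big|\le\frac{|\pi_i(\xi)-\pi_i(\eta)|}{\mu}+\frac{|\xi(\zeta)-\eta(\zeta)|}{\mu^2}.$$
If one of them is zero, the first term on the right suffices. Hence both the supremum and the Lipschitz constant of $u_i(\cdot,\zeta)$ are $O(r^{2\nu}/\mu^2)=O(r^2)$, uniformly in $\zeta$.

For every $j\in\mathbb Z$ define
$$c_j(\xi)=\sum_i\int_{\Gamma_i}u_i(\xi,\zeta)\,\zeta^{-j}\,d\omega_i(\zeta),$$
where $\omega_i$ is normalised arc length. These functions are Lipschitz. When $\mathbb K=\mathbb R$ they are real, by conjugation symmetry. For $j\le0$ we have $|\zeta^{-j}|\le1$, so $[c_j]=O(r^2)$.

Since $\sum\pi_i=1$, we have $\sum_{l<N}\xi_lc_{m-l}(\xi)=t_m$ for $0\le m<N$. The coefficient of $z^m$ in $G(\xi)$ is therefore
$$-\sum_{m\le l<N}\xi_lc_{m-l}(\xi).$$
Only functions $c_j$ with $j\le0$ occur here. Thus $[G]=O(r^2)$, and we take $r$ small. ∎

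A *selector* for a $d\times d$ matrix $S$ is a map
$$\xi\mapsto\Phi_\xi=\sum_{j=1}^N\phi_j(\xi)z^j\in\mathcal P\qquad(\xi\in\mathbb K^d),$$
where $N$ is finite and the $\phi_j$ are compactly supported Lipschitz functions. Its *output* is the bounded map $F(\xi)=\Phi_\xi(S)\xi$.

Let $B$ be a non-negative matrix. We say that $F$ is *$(B,\delta)$-dominated* if for all $\xi,\eta$ there is a non-negative matrix $E$, which may depend on $\xi$ and $\eta$, such that
$$\|E\|_s\le\delta,\qquad |F(\xi)-F(\eta)|\le(B+E)|\xi-\eta|.$$

We use the following observation to absorb errors into $E$.

> $(*)$ A non-negative vector $v$ with $\|v\|_1\le\delta\|\xi-\eta\|_\infty$ equals $E|\xi-\eta|$ for some non-negative $E$ with $\|E\|_s\le\delta$.

To see this, take $E$ with a single non-zero column, at a coordinate where $|\xi-\eta|$ is largest.

We also use the cutoff
$$\chi_R(\xi)=\min\{1,(2-\|\xi\|_\infty/R)_+\}.$$
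In any dimension, for the norm $\|\cdot\|_\infty$, it is $1/R$-Lipschitz. The map $\xi\mapsto\chi_R(\xi)\xi$ is $3$-Lipschitz and bounded by $2R$.

**Lemma 4 (new selectors).** *Let $S'$ be a doubling of a $d\times d$ matrix. Let $1\le i,j\le d$ and $\gamma,\delta,R_0>0$. There is a selector for $S'$ whose output $F$ has the following properties.*

- **(N1)** *$\|F(\xi)-5e_j\|_1\le\delta$ whenever $\xi=(a,b,w)$ satisfies $\|\xi\|_\infty\le R_0$ and $|b_i|\ge10/\gamma$.*
- **(N2)** *$F$ is $(B,\delta)$-dominated, where $B$ has exactly one non-zero entry, equal to $\gamma$.*

*Proof.* Choose $R\ge R_0$ with $5/R\le\delta/2$. Put
$$\vartheta(\xi)=\chi_R(\xi)\min\{1,(\gamma|b_i|/5-1)_+\}.$$
This function vanishes outside the compact set $K=\{\|\xi\|_\infty\le2R,\ |b_i|\ge5/\gamma\}$. By (D4), Lemma 3 applies to $K$ and $t=5e_j$. Use the functions $\vartheta c_l$, extended by zero, as the coefficients of the selector. Its output is
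$$F=5\vartheta e_j+\vartheta G.$$
Here $\vartheta G$ is extended by zero, and $[\vartheta G]\le(1+[\vartheta])[G]$. So we may arrange that $[\vartheta G]\le\delta/2$. This gives (N1). Also,
$$5|\vartheta(\xi)-\vartheta(\eta)|\le\gamma|\xi_{d+i}-\eta_{d+i}|+\frac5R\|\xi-\eta\|_\infty.$$
Together with $(*)$, this gives (N2). ∎

**Lemma 5 (successors).** *Let $\Phi$ be a selector for a nilpotent matrix $S$, with output $F$, and let $\delta,R_0>0$. If $\varepsilon$ is small enough, then every $\varepsilon$-doubling $S'$ has a selector $\Phi'$, with output $F'$, having the following properties.*

- **(S1)** *For all $\xi$, $\ \|\Phi'_\xi\|_1\le1$ and $\|\Phi'_\xi(S')\|_s\le\sup_\eta\|\Phi_\eta(S)\|_s+\delta$.*
- **(S2)** *If $\xi=(a,b,w)$ and $\|\xi\|_\infty\le R_0$, then*
$$\big\|F'(\xi)-\big(5F(a/5),\tfrac12F(2b),0\big)\big\|_1\le\delta.$$
- **(S3)** *If $F$ is $(B,\delta')$-dominated, then $F'$ is $(B\oplus B\oplus0,\ \delta'+\delta)$-dominated.*

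*Proof.* Put $F^\#(a,b,w)=(5F(a/5),\frac12F(2b),0)$. Then $\sup\|F^\#\|_1\le6\sup\|F\|_1$. Before choosing the doubling, fix $R\ge R_0$ such that $6\sup\|F\|_1/R\le\delta/2$. Define
$$\Phi'_\xi(z)=\chi_R(\xi)\big(\Phi_{a/5}(f(z))+\Phi_{2b}(g(z))\big).$$
This is a selector.

Write $\Phi_\eta=\sum_{j=1}^N\phi_j(\eta)z^j$. By (D3),
$$f(S')^j=(S^j\oplus0\oplus0)+E_j,\qquad g(S')^j=(0\oplus S^j\oplus0)+E_j',$$
where
$$\|E_j\|_\Sigma,\ \|E_j'\|_\Sigma\le(\|S\|_\Sigma+\varepsilon)^j-\|S\|_\Sigma^j.$$
Since also $\|f\|_1,\|g\|_1<\varepsilon$, property (S1) holds for small $\varepsilon$.

We have $F'=\chi_RF^\#+G$, where
$$G(\xi)=\sum_{j=1}^N\big(\phi_j(a/5)E_j+\phi_j(2b)E_j'\big)\,\chi_R(\xi)\xi.$$
Thus $[G]=O(\varepsilon)$. The constant depends only on $S$, $\Phi$ and $R$, and not on the size of $S'$. Take $\varepsilon$ so small that $[G]\le\delta/2$. This proves (S2).

It also gives
$$|F'(\xi)-F'(\eta)|\le|F^\#(\xi)-F^\#(\eta)|+v,$$
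where
$$v=|\chi_R(\xi)-\chi_R(\eta)|\,|F^\#(\eta)|+|G(\xi)-G(\eta)|$$
satisfies $\|v\|_1\le\delta\|\xi-\eta\|_\infty$. If $F$ is $(B,\delta')$-dominated, then $F^\#$ is $(B\oplus B\oplus0,\delta')$-dominated, because the scalar factors in its definition cancel. Now $(*)$ gives (S3). ∎

## 5. Construction of the matrix

Nothing in this section depends on the space $Z$.

Let $(p_n)_{n\ge0}$ list the polynomials $p\in\mathcal P$ with $p'(0)\ne0$ and rational coefficients (Gaussian rational if $\mathbb K=\mathbb C$), each infinitely often.

We construct nilpotent $d_n\times d_n$ matrices $S_n$ and finite families $\mathcal C_n$ of selectors for $S_n$. Start with $d_0=1$, $S_0=0$ and $\mathcal C_0=\varnothing$. Stage $n$ has three steps.

1. Choose $\delta_n>0$. For $n=0$, take any $\delta_0\le1/10$. For $n\ge1$, require $\delta_n\le\delta_{n-1}/10$ and
$$L(q)\delta_n\le2^{-n}\quad\text{for }q=z^{k_{n-1}}\text{ and for all }q=\Phi_\xi\text{ with }\Phi\in\mathcal C_n. \tag{5}$$
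This is possible because each selector has bounded degree and bounded coefficients.

2. Choose $0<\varepsilon_n\le\delta_n/(3\cdot6^{n+1})$ so small that Lemma 5 applies to every member of $\mathcal C_n$, with $\delta=\delta_n$ and $R_0=6^{n+1}$. Let $S_{n+1}$ be an $\varepsilon_n$-doubling of $(S_n,p_n)$, with associated matrix $U_n$ and exponent $k_n$.

3. Let $\mathcal C_{n+1}$ consist of one successor of each member of $\mathcal C_n$, given by Lemma 5, and one new selector for each pair $i,j\le d_n$, given by Lemma 4 with $\gamma=4^{-n}$, $\delta=\delta_n$ and $R_0=6^{n+1}$.

Note that $\delta_n\le10^{-n}$ and $\sum_{m\ge n}\delta_m\le2\delta_n$.

Next we change coordinates. Define invertible $d_n\times d_n$ matrices by $H_0=I$ and
$$H_{n+1}(v,u,w)=\big(5H_nv,\ \tfrac12(H_nv+u),\ w\big). \tag{6}$$
Their inverses are given by
$$H_{n+1}^{-1}(a,b,w)=\big(\tfrac15H_n^{-1}a,\ 2b-\tfrac15a,\ w\big). \tag{7}$$
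By induction, $\|H_n\|_s\le6^n$ and $\|H_n^{-1}\|_s\le3$. For any matrices $B,C$ of the appropriate sizes,
$$H_{n+1}^{-1}(B\oplus B\oplus C)H_{n+1}=H_n^{-1}BH_n\oplus B\oplus C.$$
Put $T_n=H_n^{-1}S_nH_n$. Then (D2) gives
$$\|T_{n+1}-T_n\oplus S_n\oplus U_n\|_s\le\delta_n, \tag{8}$$
$$\|T_{n+1}^{k_n}-p_n(T_n)\oplus p_n(S_n)\oplus U_n^{k_n}\|_s\le\delta_n. \tag{9}$$
By (D2), (8) and induction, $\|S_n\|_s$ and $\|T_n\|_s$ are at most $1+\sum_{m<n}\delta_m\le1+2\delta_0$.

Consider the infinite matrices
$$\widehat T_n=T_n\oplus\bigoplus_{m\ge n}(S_m\oplus U_m).$$
By (8), $\|\widehat T_{n+1}-\widehat T_n\|_s\le\delta_n$. So they converge to a matrix $T$ with
$$\|T-\widehat T_n\|_s\le2\delta_n,\qquad \|T\|_s\le1+2\delta_0. \tag{10}$$
Since $\delta_0$ may be taken arbitrarily small, this gives the bounds in Theorem A.

**Lemma 6.** *For every $q\in\mathcal P$ and every $n$, there is an infinite matrix $Q$ such that*
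$$\|q(T)-q(T_n)\oplus Q\|_s\le2L(q)\delta_n,\qquad \|Q\|_s\le\max\{\|q(S_n)\|_s,\|q\|_1\}+2L(q)\delta_n.$$

*Proof.* Take $Q=\bigoplus_{m\ge n}(q(S_m)\oplus q(U_m))$. The first estimate follows from (1) and (10). For the second, $\|q(U_m)\|_s\le\|q\|_1$, and (1) and (D2) give
$$\|q(S_{m+1})\|_s\le\max\{\|q(S_m)\|_s,\|q\|_1\}+L(q)\delta_m.$$
Now use induction on $m$. ∎

## 6. Every non-zero vector is cyclic

Fix a space $Z$ with a symmetric basis, normed as in Section 2. By (2), $T$ is bounded on $Z$. Let $P_n$ be the projection onto the first $d_n$ coordinates. We extend finite vectors by zeros.

**Proposition 7.** *Let $x\in Z$ be non-zero, and let $y\in Z^*$ satisfy $y(q(T)x)=0$ for all $q\in\mathcal P$. Then $y=0$.*

*Proof.* We may assume that $\|x\|\le1$ and $\|y\|\le1$. Write $P_{m+1}x=(P_mx,u_m,w_m)$, so that $u_m$ occupies the coordinates
$$I_m=\{d_m+1,\dots,2d_m\}.$$
Put $\xi_m=H_mP_mx$. Then $\|\xi_m\|_\infty\le6^m$, and (6) gives
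$$\xi_{m+1}=\big(5\xi_m,\ \tfrac12(\xi_m+u_m),\ w_m\big). \tag{11}$$
Since $x\ne0$, there is $c>0$ such that $\|\xi_m\|_\infty\ge c5^m$ for all large $m$. Also $\|u_m\|_\infty\le1$. Hence there is $n_0\ge2$ such that
$$\big\|\tfrac12(\xi_n+u_n)\big\|_\infty\ge10\cdot4^n\qquad(n\ge n_0). \tag{12}$$

Define
$$Y_m=\max_{l\in I_m}|y(e_l)|,\qquad \sigma_n=\sum_{m\ge n}2^mY_m\in[0,\infty],\qquad \beta_n=4^{-n}\min\{1,\sigma_n\}+8\delta_n.$$
Then $Y_m\le1$, and $(\beta_n)$ is non-increasing. Steps 1–3 prove that
$$\big|y(H_n^{-1}e_j)-y(e_{d_n+j})\big|\le\beta_n\qquad(n\ge n_0,\ 1\le j\le d_n). \tag{13}$$
Step 4 deduces that $y=0$.

*Step 1: vectors almost annihilated by $y$.* Fix $n\ge n_0$ and $j\le d_n$. Let $i$ be a coordinate at which the norm in (12) is attained. Let $\Phi^{n+1}\in\mathcal C_{n+1}$ be the new selector for $(i,j)$, and let $\Phi^{m+1}$ be the successor of $\Phi^m$ for each $m>n$. Write $F_m$ for the output of $\Phi^m$, and put
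$$q_m=\Phi^m_{\xi_m},\qquad z_m=q_m(T_m)P_mx=H_m^{-1}F_m(\xi_m).$$
By (S1), both $\|q_m\|_1$ and $\|q_m(S_m)\|_s$ are bounded in $m$. By Lemma 6, (2) and (5), there is $C$ independent of $m$ with
$$\|q_m(T)x-z_m\|\le C\|x-P_mx\|+2^{1-m}.$$
The right side tends to zero. Therefore
$$y(z_m)\to0. \tag{14}$$

*Step 2: the form of these vectors.* By (N1), $\|F_{n+1}(\xi_{n+1})-5e_j\|_1\le\delta_n$. Applying (7) gives
$$\big\|z_{n+1}-(H_n^{-1}e_j-e_{d_n+j})\big\|_1\le3\delta_n.$$
For $m>n$, (S2) and (11) give
$$\big\|F_{m+1}(\xi_{m+1})-\big(5F_m(\xi_m),\tfrac12F_m(\xi_m+u_m),0\big)\big\|_1\le\delta_m.$$
Applying (7) again, we get
$$\|z_{m+1}-(z_m,D_m,0)\|_1\le3\delta_m,\qquad\text{where } D_m=F_m(\xi_m+u_m)-F_m(\xi_m).$$
Regard $D_m$ as a vector of $Z$ supported on $I_m$. Summing, for every $N>n$ we have
$$\Big\|z_N-(H_n^{-1}e_j-e_{d_n+j})-\sum_{n<m<N}D_m\Big\|_1\le6\delta_n. \tag{15}$$

*Step 3: the tail.* By (N2) and (S3), $F_m$ is $(B_m,2\delta_n)$-dominated. Here $B_{n+1}$ has a single non-zero entry $4^{-n}$, and $B_{m+1}=B_m\oplus B_m\oplus0$. Thus
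$$\|B_m\|_s=4^{-n},\qquad \|B_m\|_\Sigma\le2^m4^{-n}.$$
We can therefore write $D_m=D_m'+D_m''$, where
$$|D_m'|\le B_m|u_m|,\qquad |D_m''|\le E_m|u_m|,\qquad \|E_m\|_s\le2\delta_n.$$
The sets $I_m$ are disjoint. Applying (2) to the block diagonal matrices formed from the $B_m$ and from the $E_m$, we obtain
$$\Big\|\sum_{n<m<N}D_m'\Big\|\le4^{-n},\qquad \Big\|\sum_{n<m<N}D_m''\Big\|\le2\delta_n.$$
We also have $|y(D_m')|\le Y_m\|D_m'\|_1\le4^{-n}2^mY_m$. Hence
$$\Big|y\Big(\sum_{n<m<N}D_m\Big)\Big|\le4^{-n}\min\{1,\sigma_n\}+2\delta_n.$$
Combining this with (14) and (15) proves (13).

*Step 4: conclusion.* By (7), $H_{n+1}^{-1}e_{d_n+j}=2e_{d_n+j}$ for $j\le d_n$. Apply (13) at level $n+1$ with index $d_n+j$, and take the maximum over $j$. This gives
$$2Y_n\le Y_{n+1}+\beta_{n+1}\qquad(n\ge n_0).$$
Since $(Y_n)$ is bounded and $(\beta_n)$ is non-increasing, iteration gives $Y_n\le\beta_n$. So, for $n\ge n_0$,
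$$\sigma_n\le\sum_{m\ge n}2^m\beta_m\le2^{1-n}\min\{1,\sigma_n\}+8\sum_{m\ge n}2^m\delta_m\le\tfrac12\min\{1,\sigma_n\}+16\cdot2^n\delta_n.$$
Thus $\sigma_n$ is finite, and $\sigma_n\le32\cdot2^n\delta_n$. It follows that $Y_n\le\beta_n\le16\delta_n$. By (13),
$$|y(H_n^{-1}e_j)|\le32\delta_n\qquad(n\ge n_0,\ j\le d_n).$$

Let $v$ be finitely supported. For large $n$ we have $v=H_n^{-1}(H_nv)$, so
$$|y(v)|\le32\delta_n\|H_nv\|_1\le32\,(6/10)^n\|v\|_1\to0.$$
Such vectors are dense in $Z$, so $y=0$. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** Fix a polynomial $p$ from the list $(p_n)$, and let $n\to\infty$ through the indices with $p_n=p$.

By (D2), $\|S_{n+1}^{k_n}\|_s$ is bounded along these indices. Apply Lemma 6 at level $n+1$ to $z^{k_n}$, and use (5) and (9). This gives
$$\|T^{k_n}-p(T_n)\oplus Q_n\|_s\to0,\qquad\text{with }\sup_n\|Q_n\|_s<\infty.$$
Lemma 6 at level $n$, applied to $p$, gives
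$$\|p(T)-p(T_n)\oplus Q_n'\|_s\to0,\qquad\text{with }\sup_n\|Q_n'\|_s<\infty.$$
Hence, as operators on $Z$,
$$T^{k_n}-p(T)=(I-P_n)A_n(I-P_n)+E_n, \tag{16}$$
where $\sup_n\|A_n\|<\infty$ and $\|E_n\|\to0$. In particular, $T^{k_n}x\to p(T)x$ for every $x\in Z$.

Every $q\in\mathcal P$ is a coefficientwise limit of polynomials of bounded degree from the list. So the closure of the orbit of $x$ contains the subspace $\{q(T)x:q\in\mathcal P\}$. If $x\ne0$, this subspace is dense, by Proposition 7 and the Hahn–Banach theorem. Thus $T$ is hypertransitive on $Z$.

Now suppose that $Z$ is reflexive, and let $0\ne y\in Z^*$. The basis is shrinking, so $P_n^*y\to y$. Taking adjoints in (16) gives $(T^*)^{k_n}y\to p(T^*)y$. By Proposition 7, no non-zero element of $Z=Z^{**}$ annihilates $\{q(T^*)y:q\in\mathcal P\}$. So the orbit of $y$ under $T^*$ is dense. ∎

The next proof uses the fact that the same matrix works on $\ell_1$, on $Z$ and on $c_0$.

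**Proof of Theorem B.** Write $X=Z\oplus Y$, where $Z$ has a symmetric basis and $Y$ is separable. Since $Z\cong Z\oplus Z$, we may assume that $Y$ is infinite-dimensional.

Let $\Lambda=\{2d_n+1:n\ge0\}$. By (D1), row $2d_n+1$ and column $2d_n+1$ of $\widehat T_n$ vanish. By (10), that row and that column of $T$ each have absolute sum at most $2\delta_n$. Hence
$$T=T'+T'',\qquad \|T''\|_\Sigma<\infty,$$
where $T'$ is the part of $T$ supported on $\Lambda^c\times\Lambda^c$. In particular, $T''$ maps $c_0$ boundedly into $\ell_1$.

By the theorem of Ovsepian and Pełczyński [OP], $Y$ has a biorthogonal system $(y_l,y_l^*)_{l\in\Lambda}$ such that $\|y_l\|=1$, $\sup_l\|y_l^*\|<\infty$, the $y_l$ span a dense subspace, and the $y_l^*$ separate points. Index the basis of the summand $Z$ by the infinite set $\Lambda^c$, and use the $y_l^*$ as coordinates on $Y$. This realises $X$ as a space of sequences indexed by $\mathbb N$, with continuous inclusions
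$$\ell_1\subset X\subset c_0,$$
and with $\ell_1$ dense in $X$.

Let $Z_0$ denote the symmetric sequence space $Z$ indexed by all of $\mathbb N$. The norms of $X$ and $Z_0$ are equivalent on sequences supported on $\Lambda^c$, and restriction to $\Lambda^c$ is bounded on both spaces. So the decomposition $T=T'+T''$ shows that the matrix $T$ defines bounded maps
$$X\to X,\qquad X\to Z_0,\qquad Z_0\to X.$$

Let $0\ne x\in X$. Since $T$ is hypertransitive on $c_0$, we have $Tx\ne0$. Since $T$ is hypertransitive on $Z_0$, the set $\{T^nx:n\ge1\}$ is dense in $Z_0$. Applying $T:Z_0\to X$, we see that the closure in $X$ of the orbit of $x$ contains $T(Z_0)$, and therefore contains $T(\ell_1)$. Finally, $T$ is hypertransitive on $\ell_1$, so $T(\ell_1)$ is dense in $\ell_1$ and hence in $X$. Thus the orbit of $x$ is dense in $X$. ∎
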